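# Compact Clifford–Klein forms have finite amenable radical

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected linear semisimple Lie group and $H$ any closed subgroup with $G/H$ non-compact. We prove that no amenable, in particular no solvable, discrete subgroup of $G$ acts properly and cocompactly on $G/H$. If $H$ is unimodular with finitely many components, a discrete group acting properly and cocompactly does not even have an infinite amenable normal subgroup. For spaces of reductive type we also prove that proper cocompact actions are stable under small deformations, and that a representation gives a compact Clifford–Klein form if and only if its reductive part does. This settles two conjectures stated by Kassel and Tholozan.

## 1. Introduction

Throughout, $G$ is the identity component of the group of real points of a connected reductive $\mathbb R$-group. Every connected linear semisimple Lie group has this form. Let $H\subset G$ be a closed subgroup. A *compact Clifford–Klein form* of $G/H$ is a quotient $\Gamma\backslash G/H$, where $\Gamma\subset G$ is discrete and acts properly and cocompactly. The space $G/H$ is of *reductive type* if $H$ has finitely many components and is stable under a Cartan involution. Such an $H$ is unimodular.

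### Previous results

Let $G$ be semisimple and $G/H$ non-compact. Benoist [B96] proved that $\Gamma$ cannot be nilpotent. Bocheński and Tralle excluded solvable $\Gamma$ for the following spaces of reductive type:

- $H$ is the semisimple part of a Levi subgroup [BT1].
- $\operatorname{rank}G=\operatorname{rank}H$, or $H^j(\mathfrak g,\mathbb R)=0$ for $j=\dim\mathfrak k+\dim\mathfrak p_H$ [BT2, Theorem 1]. From this they treat the symmetric spaces of absolutely simple groups, with a list of exceptions.
- $G/H$ is a 3-symmetric space of an absolutely simple group [BT2, BT3].

In [BT1] they also ask whether a compact manifold with solvable fundamental group can be locally modelled on a space of reductive type.

When $\operatorname{rank}_{\mathbb R}G-\operatorname{rank}_{\mathbb R}H=1$, Kassel and Tholozan [KT] proved that $\Gamma$ is word hyperbolic, which settles the solvability question in that case. Many particular spaces have no compact forms at all; see [KMT] and its references. To my knowledge, the solvability question has remained open for general spaces of reductive type.

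### New results

The first theorem removes every hypothesis on $H$ from [BT2, Theorem 1].

**Theorem A.** *Let $G$ be semisimple and let $H$ be any closed subgroup with $G/H$ non-compact. Then no amenable discrete subgroup of $G$ acts properly and cocompactly on $G/H$.*

Here $H$ may be non-reductive, non-unimodular, or have infinitely many components. For a class containing all spaces of reductive type, we prove more.

**Theorem B.** *Let $G$ be semisimple and let $H$ be a closed unimodular subgroup with finitely many components.*

1. *If a discrete subgroup $\Gamma\subset G$ acts properly and cocompactly on $G/H$, then every amenable subgroup of $\Gamma$ that is normal, or merely commensurated, is finite.*
2. *If $G/H$ is non-compact, then every closed manifold with a $(G,G/H)$-structure, complete or not, has non-amenable holonomy group.*

Part 2 answers the question of [BT1].

The Zariski closure of $\Gamma$ can still have a non-trivial unipotent radical [KT, §8]. Our last theorem shows that this radical can always be discarded. Let $\Gamma$ be finitely generated and $\rho:\Gamma\to G$ a homomorphism. Let $\mathbf L=\mathbf L_{\rm red}\ltimes\mathbf U$ be a Levi decomposition of the Zariski closure of $\rho(\Gamma)$. The *reductive part* $\rho_{\rm red}:\Gamma\to G$ is $\rho$ followed by the projection to $\mathbf L_{\rm red}$. Call $\rho$ *uniform* if it is injective and its image is discrete and acts properly and cocompactly on $G/H$.

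**Theorem C.** *Let $G$ be reductive and $G/H$ of reductive type.*

1. *The uniform homomorphisms form an open subset of $\operatorname{Hom}(\Gamma,G)$.*
2. *A homomorphism $\rho$ is uniform if and only if $\rho_{\rm red}$ is uniform.*

Part 1 is [KT, Conjecture 1.7]. It was known for standard quotients, by Kassel [Ka], and in real corank one [KT, Theorem 1.9]. The "only if" direction of part 2 is conjectured in [KT, §8]. Lemma 8.4 there addresses it under the assumption that $\rho_{\rm red}(\Gamma)$ is discrete, and we prove this discreteness.

Theorems A and B need semisimplicity, as $\mathbb Z\subset\mathbb R$ shows. Theorem A also fails for the non-linear group $\widetilde{SL}_2(\mathbb R)$, whose centre acts properly and cocompactly on the line $\widetilde{SL}_2(\mathbb R)/AN$. I do not know whether Theorem B(1) holds for non-unimodular $H$.

## 2. Preliminaries

Fix a Cartan involution $\theta$, with $K=G^\theta$ and $\mathfrak g=\mathfrak k+\mathfrak p$. Fix an Iwasawa decomposition $G=KAN$, with Weyl group $W$. Let $\operatorname{pr}:\mathfrak a+\mathfrak n\to\mathfrak a$ be the projection.

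A closed subgroup $J$ acts properly on $G/H$ if and only if $J\cap CHC^{-1}$ is compact for every compact $C\subset G$. It acts cocompactly if and only if $G=JCH$ for some compact $C$. Both conditions are symmetric in $J$ and $H$. Both are unchanged when $J$ is replaced by a conjugate or by a closed cocompact subgroup. A discrete group satisfying both is finitely generated, because $G/H$ is connected. It is then virtually torsion-free by Selberg's lemma.

Let $\Delta\subset G$ be amenable as an abstract group. By the Tits alternative it is virtually solvable. So a finite-index subgroup of $\Delta$ has connected solvable Zariski closure $\mathbf R$ and lies in $R=\mathbf R(\mathbb R)^0$. By the structure theory of solvable algebraic groups, after conjugation in $G$,

$$R=T\ltimes R_s,\qquad T\text{ a compact torus},\qquad R_s\subset AN. \tag{1}$$

Here $R_s$ is the product of the unipotent radical and the identity component of a maximal split torus.

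The next lemma is standard. Monod [Mon, §3] uses these two facts to show that the continuous cohomology of $G$ restricts trivially to a minimal parabolic subgroup in positive degrees.

**Lemma 1.** *Let $G$ be semisimple.*

(a) *Restriction $H^*(\mathfrak a+\mathfrak n)\to\Lambda^*\mathfrak a^*$ is an isomorphism, with inverse $\operatorname{pr}^*$.*

(b) *For $j\ge1$, neither $\Lambda^j\mathfrak a$ nor $\Lambda^j\mathfrak a^*$ has a non-zero $W$-invariant vector.*

*Proof.* (a) The algebra $\mathfrak a$ acts semisimply on the complex $\Lambda^*(\mathfrak a+\mathfrak n)^*$ and trivially on its cohomology. So the cohomology is that of the weight-zero subcomplex. A non-empty sum of positive roots is non-zero, so this subcomplex is $\operatorname{pr}^*\Lambda^*\mathfrak a^*$. Its differential is zero.

(b) If $\xi\in\Lambda^j\mathfrak a$ is fixed by the reflection in a root $\alpha$, then $\xi\in\Lambda^j(\ker\alpha)$, so the contraction $\iota_\alpha\xi$ vanishes. The roots span $\mathfrak a^*$, so a $W$-invariant $\xi$ is zero. Finally, $\mathfrak a\cong\mathfrak a^*$ as $W$-modules. ∎

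## 3. Proof of Theorem A

Suppose that an amenable discrete group $\Gamma$ acts properly and cocompactly on the non-compact space $G/H$. Then $\Gamma$ is infinite.

The space $G/H$ need not carry a $G$-invariant measure. We will use the Cartan involution to construct an $AN$-invariant one. This measure yields a cocycle on $\mathfrak a+\mathfrak n$ with a positivity property that contradicts Lemma 1.

### 3.1. A connected hull

This step is a version of the syndetic hull construction, which is also used in [BT1, BT2].

After passing to a finite-index subgroup and conjugating, $\Gamma$ is a Zariski-dense subgroup of a group $R$ as in (1). Put $D=[\mathbf R,\mathbf R](\mathbb R)$. The group $[\Gamma,\Gamma]$ is discrete and Zariski dense in the unipotent group $D$, hence cocompact in it [R, Chapter II]. So $\Gamma D$ is closed, and $\Gamma D/D$ is discrete in
$$R/D=T\times(R_s/D).$$
Its projection to the vector group $R_s/D$ is a lattice in its linear span. Let $B\subset R_s$ be the preimage of this span.

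Both $\Gamma$ and $B$ are cocompact in the closed group $TB$. This group has a lattice, so it is unimodular, and so is its normal subgroup $B$. Thus:

> $B$ is a closed connected unimodular subgroup of $AN$, of dimension $d\ge1$, acting properly and cocompactly on $G/H$.

The map $\exp:\mathfrak b\to B$ is a diffeomorphism, as for every connected subgroup of $AN$.

**Lemma 2.** *Let $J\subset G$ be a closed, connected, simply connected solvable subgroup acting properly on $G/H$. Then $G\to G/J$ has a smooth $H$-equivariant section $s$. The map $\beta:G\to J$ defined by $g=s(gJ)\beta(g)$ satisfies*
$$\beta(hgj)=\beta(g)j\qquad(h\in H,\ j\in J).$$

*Proof.* Choose closed subgroups $J=J_0\supset\dots\supset J_r=\{e\}$ with $J_{i+1}$ normal in $J_i$ and $J_i/J_{i+1}\cong\mathbb R$. The group $H$ acts properly on $G/J_i$, and acts by automorphisms on the principal $\mathbb R$-bundle $G/J_{i+1}\to G/J_i$.

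Take any smooth section $s_0$ of this bundle. Take a smooth cut-off function $\kappa\geq 0$ for the proper action on the base, so that $\int_H\kappa(h^{-1}y)\,dh=1$ for left Haar measure. The fibres are affine lines, so the barycentre
$$y\longmapsto\int_H\kappa(h^{-1}y)\;h\,s_0(h^{-1}y)\,dh$$
is a smooth $H$-equivariant section. Compose these sections to obtain $s$. The identity for $\beta$ follows from equivariance. ∎

### 3.2. An $AN$-invariant measure

If $x=k\exp X$ with $k\in K$ and $X\in\mathfrak p$, then $\theta(x)^{-1}=(\exp X)k^{-1}$. Hence

$$\theta(x)^{-1}\in KxK\qquad\text{for all }x\in G. \tag{2}$$

**Lemma 3.** *The group $\theta(\Gamma)$ acts properly and cocompactly on $G/H$.*

*Proof.* It suffices to prove this for $B'=\theta(B)$. If $C$ is compact and $KC=C$, the set $CHC^{-1}$ is bi-$K$-invariant and stable under inversion. By (2) it is $\theta$-stable. So $B'$ acts properly.

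Let $p:G\to G/B$ and $p':G\to G/B'$ be the projections. Let $s,\beta$ and $s',\beta'$ be given by Lemma 2 for $B$ and $B'$. Put
$$\psi=p's:G/B\to G/B',\qquad\psi'=ps':G/B'\to G/B.$$
The maps $g\mapsto g\exp(-t\log\beta'(g))$, for $0\le t\le1$, form an $H$-equivariant homotopy from $\mathrm{id}_G$ to $s'p'$. Hence $\psi'\psi$ is $H$-equivariantly homotopic to the identity of $G/B$.

A continuous equivariant map from a cocompact $H$-space to a proper $H$-space is proper. Therefore $\psi$ is proper, and $\psi'\psi$ is properly homotopic to the identity.

Let $y$ be a regular value of $\psi'\psi$. Its preimage has odd cardinality and is a disjoint union of fibres of $\psi$. So one of these fibres has odd cardinality. The differential of $\psi$ is invertible along this fibre, since $\dim G/B=\dim G/B'$. Thus $\psi$ has non-zero degree modulo 2. As $G/B'$ is connected, $\psi$ is surjective. So $H$ acts cocompactly on $G/B'$, which means that $B'$ acts cocompactly on $G/H$. ∎

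**Lemma 4.** *There is a non-zero $AN$-invariant positive Radon measure $\nu$ on $G/H$.*

*Proof.* By properness, the formula
$$\nu_0(\varphi)=\sum_{\gamma\in\Gamma}\int_K\varphi(\gamma kH)\,dk,\qquad\varphi\in C_c(G/H),$$
defines a Radon measure. Let $\varphi\ge0$ be $K$-invariant. The function $P(x)=\int_K\varphi(xkH)\,dk$ is bi-$K$-invariant, so $P(x)=P(\theta(x)^{-1})$ by (2). Put $\bar\varphi(z)=\sum_{\gamma\in\Gamma}\varphi(\theta(\gamma)z)$. For every $g\in G$,

$$(g_*\nu_0)(\varphi)=\sum_\gamma P(g\gamma)=\sum_\gamma P\big(\theta(\gamma)^{-1}\theta(g)^{-1}\big)=\int_K\bar\varphi\big(\theta(g)^{-1}kH\big)\,dk. \tag{3}$$

By Lemma 3, $\bar\varphi$ is bounded. If $\varphi$ is positive on a sufficiently large compact set, $\bar\varphi$ is also bounded below by a positive constant.

Every function in $C_c(G/H)$ is dominated by a $K$-invariant one. So (3) shows that the weak-$*$ closed convex hull of $\{g_*\nu_0:g\in G\}$ is compact and does not contain $0$. The solvable group $AN$ acts on this hull by continuous affine maps. It has a fixed point, by the Markov–Kakutani theorem applied along its derived series. ∎

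### 3.3. A positive cocycle

Fix a non-zero $v\in\Lambda^d\mathfrak b$ and use it to orient $B$.

**Lemma 5.** *There is a cocycle $\alpha\in\Lambda^d(\mathfrak a+\mathfrak n)^*$ such that $\alpha(\operatorname{Ad}(y)v)>0$ for every $y\in G$ with $yBy^{-1}\subset AN$.*

*Proof.* Let $s$ and $\beta:G\to B$ be as in Lemma 2. Since $s(G/B)$ is $H$-cocompact, the $\beta$-preimage of any compact set lies in $HC$ for some compact $C$. Choose a compactly supported $d$-form $\eta$ on $B$ with integral $1$, and put $\tau=\beta^*\eta$. This form on $G$ is closed, left $H$-invariant, and supported in a set $HC$.

For $x,x'\in G$, consider the map $B\to B$ given by $b\mapsto\beta(xbx')$. Since $B$ acts properly on $G/H$, these maps are proper, uniformly for $x,x'$ in compact sets. Since $G$ is connected, each is properly homotopic to the translation $b\mapsto\beta(e)b$. So each has degree $1$, and

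$$\int_{xBx'}\tau=1\qquad(x,x'\in G). \tag{4}$$

For $z=gH$, let $\tau^z$ be the push-forward of $\tau$ under left translation by $g$. This is well defined and supported in $gHC$. Set
$$\omega=\int_{G/H}\tau^z\,d\nu(z).$$
On a compact subset of $G$, only a compact set of $z$ contributes. So $\omega$ is a smooth closed form on $G$, and it is left $AN$-invariant by Lemma 4. Let $\alpha$ be its restriction to $AN$.

Suppose $B_1=yBy^{-1}\subset AN$, and put $v_1=\operatorname{Ad}(y)v$. Let $db$ be the Haar measure on $B_1$ giving $v_1$ volume $1$. The function $u(z)=(\tau^z)_e(v_1)$ lies in $C_c(G/H)$, and $\alpha(v_1)=\int u\,d\nu$. By (4),
$$\int_{B_1}u(b^{-1}z)\,db=\int_{B_1}\tau^z=1\qquad\text{for all }z.$$

The group $B_1$ is unimodular and acts properly and cocompactly. So there is $\varphi\in C_c(G/H)$ with $\varphi\ge0$ and $\int_{B_1}\varphi(bz)\,db=1$ for all $z$. By Fubini's theorem and the $B_1$-invariance of $\nu$,
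$$\alpha(v_1)=\iint u(z)\varphi(bz)\,d\nu(z)\,db=\iint u(b^{-1}z)\varphi(z)\,d\nu(z)\,db=\int\varphi\,d\nu.$$
The last integral is positive, because $\nu\neq0$ is $B_1$-invariant and the $B_1$-translates of $\{\varphi>0\}$ cover $G/H$. ∎

### 3.4. The contradiction

By Lemma 1(a), $\alpha-\operatorname{pr}^*(\alpha|_{\mathfrak a})$ is a coboundary. Top-degree coboundaries on a unimodular Lie algebra vanish. So Lemma 5 gives

$$\alpha\big(\operatorname{pr}\operatorname{Ad}(y)v\big)>0\qquad\text{whenever }\operatorname{Ad}(y)\mathfrak b\subset\mathfrak a+\mathfrak n. \tag{5}$$

Taking $y=e$ shows that $\operatorname{pr}$ is injective on $\mathfrak b$. Since $[\mathfrak b,\mathfrak b]\subset\mathfrak n$, the algebra $\mathfrak b$ is abelian.

Write $X=X_s+X_n$ for the Jordan decomposition of $X\in\mathfrak b$. Because $\mathfrak b$ is abelian, both parts depend linearly on $X$, and all these parts commute with one another. The $X_s$ have real eigenvalues, so they can be simultaneously conjugated into $\mathfrak a$. Let $\sigma:\mathfrak b\to\mathfrak a$ be the resulting linear map.

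Fix $w\in W$ and choose $g\in G$ with $\operatorname{Ad}(g)X_s=w\sigma(X)$ for all $X\in\mathfrak b$. The centralizer $\mathfrak m$ of $w\sigma(\mathfrak b)$ is reductive and contains $\mathfrak a$. Its Iwasawa nilpotent subalgebra is $\mathfrak m\cap\mathfrak n$. The elements $\operatorname{Ad}(g)X_n$ form a subalgebra of $\mathfrak m$ consisting of nilpotent elements. So an inner automorphism of $\mathfrak m$ moves them into $\mathfrak m\cap\mathfrak n$, and it fixes $w\sigma(\mathfrak b)$ pointwise.

We obtain $y_w\in G$ with
$$\operatorname{Ad}(y_w)X\in w\sigma(X)+\mathfrak n\qquad(X\in\mathfrak b).$$
Put $\bar v=(\Lambda^d\sigma)(v)\in\Lambda^d\mathfrak a$. By (5), $\alpha(w\bar v)>0$ for every $w\in W$. But $\sum_w w\bar v=0$ by Lemma 1(b), since $d\ge1$. This contradiction proves Theorem A. ∎

## 4. Proof of Theorem B

In this section $H$ is unimodular with finitely many components. Since $G/H^0\to G/H$ is a finite cover, we may assume that $H$ is connected. For part 2, this replaces the given manifold by a finite cover.

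Conjugate $H$ so that $K_H=K\cap H$ is maximal compact in $H$. Put
$$\Sigma=K/K_H,\qquad n=\dim G/H,\qquad q=\dim\Sigma,\qquad d=n-q.$$
The space $G/H$ has a $G$-invariant volume form. Let $\Omega$ be its pull-back under $G/K_H\to G/H$, a bundle with contractible fibres. The use of $\Omega$ follows Kobayashi–Ono [KO], Morita [Mor] and Tholozan [Th].

### 4.1. Proof of Theorem B(2)

Here $G$ is semisimple and $G/H$ is non-compact. Then $n>q$, since $\Sigma$ is a compact submanifold of the connected manifold $G/H$. We first show that $\Omega$ has an $AN$-invariant primitive.

We have $G/K_H=AN\times\Sigma$. The complex of $AN$-invariant forms on it is the tensor product of $\Lambda^*(\mathfrak a+\mathfrak n)^*$ with the de Rham complex of $\Sigma$. By Lemma 1(a), restriction to $A$-invariant forms on $A\times\Sigma$ identifies its cohomology with
$$\Lambda^*\mathfrak a^*\otimes H^*(\Sigma).$$
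An element $k\in N_K(\mathfrak a)$ preserves $\Omega$ and acts on $A\times\Sigma$ by $(a,x)\mapsto(kak^{-1},kx)$. It acts trivially on $H^*(\Sigma)$, because $K$ is connected. So the class of $\Omega$ lies in $(\Lambda^*\mathfrak a^*)^W\otimes H^*(\Sigma)$, which equals $H^*(\Sigma)$ by Lemma 1(b). This class has degree $n>q$, so it vanishes.

Now let $M$ be a closed $(G,G/H)$-manifold with amenable holonomy. After passing to a finite cover and conjugating, the holonomy lies in a group $R=T\ltimes R_s$ as in (1). Averaging our primitive over $T$ gives an $R$-invariant primitive of $\Omega$, because $T$ normalizes $R_s$.

The developing map $\widetilde M\to G/H$ lifts to a smooth equivariant map $\widetilde M\to G/K_H$, since the fibres are contractible. Under this lift, $\Omega$ and its primitive pull back to forms on $M$. So $M$ has an exact volume form, contradicting Stokes' theorem. ∎

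### 4.2. The volume class

For the rest of this section $G$ is reductive unless stated otherwise. Write $\operatorname{cd}$ for cohomological dimension over $\mathbb R$, and $H_c^*$ for continuous cohomology with real coefficients. The next lemma is essentially contained in [K89, Mor, Th].

**Lemma 6.** *Let a torsion-free discrete group $\Gamma\subset G$ act properly and cocompactly on $G/H$. Then $\operatorname{cd}\Gamma=d$, and some class $\xi\in H^d_c(G)$ restricts non-trivially to $\Gamma$.*

*Proof.* The manifold $E=\Gamma\backslash G/K_H$ is homotopy equivalent to the closed $n$-manifold $\Gamma\backslash G/H$, and $[\Omega]\neq0$ in $H^n(E;\mathbb R)$. It also fibres over the aspherical manifold $\Gamma\backslash G/K$, with closed orientable fibre $\Sigma$ and connected structure group $K$.

Put $c=\operatorname{cd}\Gamma<\infty$, and choose an $\mathbb R\Gamma$-module $V$ with $H^c(\Gamma;V)\ne0$. The top corner of the Serre spectral sequence gives $H^{c+q}(E;V)\cong H^c(\Gamma;V)$. Hence $c\le d$.

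With real coefficients, the spectral sequence now shows that integration along the fibre $H^n(E;\mathbb R)\to H^d(\Gamma;\mathbb R)$ is an isomorphism. The fibre integral of $\Omega$ is a closed $G$-invariant form on $G/K$. By the van Est isomorphism it defines the required class $\xi$. In particular $c=d$. ∎

We also need the following standard fact:

$$\rho_{\rm red}\text{ is a pointwise limit of $G$-conjugates of }\rho. \tag{6}$$

Indeed, by Borel–Tits [BoT], $\mathbf L$ lies in a parabolic $\mathbb R$-subgroup whose unipotent radical contains $\mathbf U$. The group $\mathbf L_{\rm red}$ lies in a Levi factor of this parabolic. Conjugate by a one-parameter group that centralizes this Levi factor and contracts the unipotent radical.

### 4.3. The radical of the Zariski closure

**Proposition 7.** *Let a discrete group $\Gamma\subset G$ act properly and cocompactly on $G/H$. Let $\rho$ be the inclusion and $\mathbf L$ the Zariski closure of $\Gamma$.*

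(a) *The homomorphism $\rho_{\rm red}$ is injective and has discrete image.*

(b) *If $G$ is semisimple, $\Gamma$ meets the solvable radical of $\mathbf L$ in a finite group.*

*Proof.* Both statements may be checked on a finite-index subgroup. For injectivity, this is because $\ker\rho_{\rm red}$ is unipotent, hence torsion-free. So assume that $\Gamma$ is torsion-free, $\mathbf L$ is connected, and $\Gamma\subset L=\mathbf L(\mathbb R)^0$.

**Step 1: the semisimple quotient.** Write $L=(L'\times A')\ltimes U$. Here $A'\cong\mathfrak a'$ is the split part of the centre of the Levi factor, and $L'$ is reductive with compact centre. Let $\mathfrak r$ be the radical of $\mathfrak l$, and let $S$ be the adjoint group of $\mathfrak l/\mathfrak r$. Let
$$\pi:L\to S,\qquad\chi:L\to\mathfrak a'$$
be the natural homomorphisms. Both factor through $L'\times A'$, and $\pi|_{L'}$ is onto with compact kernel. Put $Q=\pi(\Gamma)$ and $\Delta=\Gamma\cap\ker\pi$.

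By Auslander's theorem [R, Theorem 8.24], the identity component of the closure of $Q$ is solvable. Its Lie algebra is normalized by $\Gamma$, so by Zariski density it is an ideal of $\mathfrak l/\mathfrak r$. It is therefore zero, and $Q$ is discrete. Passing again to a finite-index subgroup, we may assume that $Q$ is torsion-free. It then acts freely on the symmetric space of $S$, so $\operatorname{cd}Q<\infty$.

The group $\Delta$ is discrete in $\ker\pi$, a solvable Lie group with finitely many components. So $\Delta$ is torsion-free polycyclic. It is thus a Poincaré duality group, of dimension equal to its Hirsch length $h$. Cohomological dimension is additive in extensions whose kernel is a Poincaré duality group and whose quotient has finite cohomological dimension (Fel'dman; see [Bi, Theorem 5.5]). By Lemma 6,

$$\operatorname{cd}Q=d-h. \tag{7}$$

**Step 2: $\chi$ embeds $\Delta$ discretely.** Represent the class $\xi$ of Lemma 6 by a continuous cocycle. Pull it back by a homomorphism $\Gamma\to G$ and evaluate it on a fixed cycle of the bar complex. The result depends continuously on the homomorphism and is invariant under conjugation. Real cohomology is dual to real homology, so (6) gives
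$$\rho_{\rm red}^*\xi=\rho^*\xi\neq0.$$

By van Est, $H^*_c(L'\times A')=H_c^*(S)\otimes\Lambda^*(\mathfrak a')^*$. Let $m$ be the dimension of the span of $\chi(\Delta)$. Choose a basis $(\ell_i)$ of $(\mathfrak a')^*$ such that $\ell_i$ vanishes on $\chi(\Delta)$ for $i>m$. For those $i$, the class $\ell_i\circ\chi\in H^1(\Gamma;\mathbb R)$ is pulled back from $Q$. Classes from $H_c^*(S)$ also pull back through $Q$.

Thus $\rho_{\rm red}^*\xi$ is a sum of terms, each a product of at most $m$ classes of degree one and a class pulled back from $Q$. Some term is non-zero, so $d-m\le\operatorname{cd}Q$. By (7), $m\ge h$.

On the other hand, $m\le\operatorname{rank}_{\mathbb Z}\chi(\Delta)\le h$. So all three numbers are equal. It follows that $\chi(\Delta)$ is discrete. It also follows that $\Delta\cap\ker\chi$ has Hirsch length zero, hence is trivial.

Since $Q$ is discrete too, $(\pi,\chi):\Gamma\to S\times\mathfrak a'$ is injective with discrete image. This map factors continuously through $\rho_{\rm red}$, which proves (a). Moreover, $[\Gamma,\Delta]\subset\Delta\cap\ker\chi=\{e\}$. So $\Delta$ is central in $\Gamma$.

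**Step 3: if $G$ is semisimple, $\Delta$ is trivial.** We use an equivariant version of the classical fact that a commutator of divergence-free vector fields has zero flux.

Suppose $e\neq z\in\Delta$. Then $z$ lies in the centre of $\mathbf L(\mathbb R)$, which has finitely many components. Replacing $z$ by a power, write $z=\exp Z$ with $Z\in\mathfrak g$ fixed by $\operatorname{Ad}\Gamma$. By Step 2 there is a homomorphism $\epsilon:\Gamma\to\mathbb R$ with $\epsilon(z)=1$. Using a partition of unity on $M=\Gamma\backslash G/H$, choose a smooth function $u$ on $G/H$ with
$$u(\gamma x)=u(x)+\epsilon(\gamma).$$

For $X\in\mathfrak g$, let $X^\sharp$ be the vector field on $G/H$ with flow $\exp(tX)$. These fields are divergence-free, and $[X^\sharp,Y^\sharp]=-[X,Y]^\sharp$. The field $Z^\sharp$ and the function $Z^\sharp u$ descend to $M$. For every $x$,
$$\int_0^1(Z^\sharp u)(\exp(tZ)x)\,dt=u(zx)-u(x)=1.$$
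The flow preserves volume, so

$$\int_MZ^\sharp u=\operatorname{vol}(M)>0. \tag{8}$$

Let $(e_i)$ and $(e^i)$ be bases of $\mathfrak g$ dual for the Killing form, and put $Y_i=[e^i,Z]$. The Casimir operator is the identity on $\mathfrak g$, so $\sum_i[e_i,Y_i]=Z$. The tensor $\sum_ie_i\otimes Y_i$ and the form $du$ are $\Gamma$-invariant. Therefore the vector field
$$\sum_i\big((e_i^\sharp u)\,Y_i^\sharp-(Y_i^\sharp u)\,e_i^\sharp\big)$$
descends to $M$. Its divergence is $\sum_i[Y_i^\sharp,e_i^\sharp]u=Z^\sharp u$. Since $M$ is closed, this contradicts (8).

So $\Delta$ is trivial. The radical of $\mathbf L$ acts trivially on $\mathfrak l/\mathfrak r$, so its intersection with $\Gamma$ lies in $\Delta$. This proves (b). ∎

**Proof of Theorem B(1).** Let $\Gamma_1\subset\Gamma$ be amenable and commensurated by $\Gamma$. By the Tits alternative, the identity component of its Zariski closure is solvable. Commensurable subgroups have the same such component. So it is normalized by $\Gamma$, hence by $\mathbf L$, and lies in the radical of $\mathbf L$. By Proposition 7(b), a finite-index subgroup of $\Gamma_1$ is finite. ∎

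## 5. Proof of Theorem C

Now $H$ is $\theta$-stable with finitely many components. Fix a non-degenerate symmetric form $\langle\,,\rangle$ on $\mathfrak g$ that is invariant under $\operatorname{Ad}G$ and $\theta$, positive on $\mathfrak p$ and negative on $\mathfrak k$. Its restriction to $\mathfrak q=\mathfrak h^\perp$ defines a $G$-invariant pseudo-Riemannian metric on $G/H$.

By [K89, Lemma 2.7], the map
$$K\times_{K\cap H}(\mathfrak p\cap\mathfrak q)\to G/H,\qquad[k,X]\mapsto k\exp(X)H,$$
is a diffeomorphism. Define
$$f(k\exp(X)H)=|X|=\langle X,X\rangle^{1/2}.$$
The function $f$ is continuous and proper, and it is smooth where it is positive. It satisfies a Gauss lemma.

**Lemma 8.** *On $\{f>0\}$ we have $\langle df,df\rangle=1$.*

*Proof.* By $K$-invariance it suffices to work at $x=\exp(X)H$, with $0\ne X\in\mathfrak p\cap\mathfrak q$. Identify $T_x(G/H)$ with $\mathfrak g/\mathfrak h$ using $\exp X$, and put $X_0=X/|X|\in\mathfrak q$. The tangent space is spanned by two kinds of vectors.

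- For $Y\in\mathfrak k$, the curve $\exp(tY)x$ has velocity $e^{-\operatorname{ad}X}Y$. Its product with $X_0$ is $\langle Y,X_0\rangle=0$.
- For $Y\in\mathfrak p\cap\mathfrak q$, the curve $\exp(X+tY)H$ has velocity $\frac{1-e^{-\operatorname{ad}X}}{\operatorname{ad}X}Y$. Its product with $X_0$ is $\langle Y,X_0\rangle$.

In both cases we used that $\operatorname{ad}X$ is skew and kills $X_0$. In both cases the product equals the derivative of $f$ along the curve. So the gradient of $f$ is $X_0$, and $\langle X_0,X_0\rangle=1$. ∎

### 5.1. Proof of Theorem C(1)

Identify $\Gamma$ with its image under a given uniform homomorphism. Assume first that $\Gamma$ is torsion-free, so that $M=\Gamma\backslash G/H$ is a closed manifold.

We use the Ehresmann–Thurston principle (see [BG]). For $\rho$ near the inclusion, it gives a local diffeomorphism
$$D:G/H\to G/H,\qquad D(\gamma x)=\rho(\gamma)D(x),$$
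which tends to the identity uniformly on compact sets as $\rho$ tends to the inclusion. The deformed developing map descends from $\widetilde M$ to $G/H$ because its holonomy factors through $\Gamma$.

Put $F=f\circ D$. Take $\rho$ so close to the inclusion that

$$|F-f|<\tfrac12\quad\text{on the compact set }\{f\le1\}. \tag{9}$$

We show that $F$ is proper.

Fix a $\Gamma$-invariant Riemannian metric on $G/H$, with norm $\|\cdot\|$ and gradient $\nabla$. It is complete. The pseudo-Riemannian metric $D^*\langle\,,\rangle$ is also $\Gamma$-invariant. Since $M$ is compact, there is $C>0$, depending on $\rho$, such that its dual quadratic form is at most $C^2\|\cdot\|^2$ on all covectors. By Lemma 8, this dual form takes the value $1$ on $dF$. Hence
$$\|\nabla F\|\ge1/C\qquad\text{on }\{F>0\}.$$

The vector field $-\nabla F/\|\nabla F\|^2$ therefore has norm at most $C$, and it decreases $F$ at unit rate. By completeness, the trajectory of a point $x$ with $F(x)\ge\frac12$ exists until it reaches $\{F=\frac12\}$. Its length up to that time is at most $CF(x)$. This defines a continuous retraction of $G/H$ onto
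$$Y=\{F\le\tfrac12\}$$
that moves each point $x$ a distance at most $CF(x)$.

In particular, $Y$ is connected. By (9), it contains $\{f=0\}$ and misses $\{f=1\}$. So $Y\subset\{f<1\}$, and $Y$ is compact. Each set $\{F\le r\}$ lies within distance $Cr$ of $Y$, so it is compact as well. Thus $F$ is proper, and hence so is $D$.

A proper local diffeomorphism to a connected manifold is surjective. So the action of $\Gamma$ through $\rho$ is cocompact. It is also proper: if $E$ is compact and $\rho(\gamma)E\cap E\ne\emptyset$, then $\gamma D^{-1}(E)\cap D^{-1}(E)\neq\emptyset$, and this holds for only finitely many $\gamma$. In particular $\rho(\Gamma)$ is discrete and $\ker\rho$ is finite, hence trivial.

For general $\Gamma$, apply this to a torsion-free subgroup $\Gamma_0$ of finite index. For $\rho$ near the inclusion, the action of $\Gamma$ through $\rho$ is then proper and cocompact, so $\ker\rho$ is finite. Finite subgroups of $\Gamma$ have order at most $[\Gamma:\Gamma_0]$, so $\Gamma$ has a largest finite normal subgroup. Every $\rho$ sufficiently near the inclusion is injective on that subgroup, hence injective. ∎

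### 5.2. Proof of Theorem C(2)

If $\rho_{\rm red}$ is uniform, then by (6) and part 1 some conjugate of $\rho$ is uniform. So $\rho$ is uniform.

Conversely, let $\rho$ be uniform. By Proposition 7(a), $\rho_{\rm red}$ is injective with discrete image. The rest of the argument uses known results; compare [KT, Lemma 8.4].

Let $\mu:G\to\overline{\mathfrak a^+}$ be the Cartan projection and $\lambda(g)=\lim_k\mu(g^k)/k$ the Jordan projection. Let $\delta$ be the distance in $\mathfrak a$ to $\mu(H)$. Since $H$ is reductive, $\mu(H)$ is a cone. So $\delta$ is positively homogeneous and $1$-Lipschitz.

The sharpness theorem [KT, Theorem 1.5] gives $c,c'>0$ such that
$$\delta(\mu(\rho\gamma))\ge c|\mu(\rho\gamma)|-c'\qquad(\gamma\in\Gamma).$$
Applying it to powers of $\gamma$ gives $\delta(\lambda(\rho\gamma))\ge c|\lambda(\rho\gamma)|$. The map $\lambda$ is continuous and conjugation-invariant, so $\lambda\circ\rho_{\rm red}=\lambda\circ\rho$ by (6).

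The Zariski closure of $\rho_{\rm red}(\Gamma)$ is reductive. By a theorem of Abels–Margulis–Soifer and Benoist [GGKW, Theorem 4.12], there is therefore $C>0$ such that for each $\gamma\in\Gamma$ some $\gamma'\in\Gamma$ satisfies
$$|\mu(\rho_{\rm red}\gamma)-\lambda(\rho_{\rm red}\gamma')|\le C.$$
It follows that
$$\delta(\mu(\rho_{\rm red}\gamma))\ge c|\mu(\rho_{\rm red}\gamma)|-(1+c)C.$$

Since $\rho_{\rm red}$ is injective with discrete image, the right side tends to infinity as $\gamma$ leaves finite subsets of $\Gamma$. By the Benoist–Kobayashi criterion [B96, K96], $\rho_{\rm red}(\Gamma)$ acts properly on $G/H$.

Finally, a finitely generated discrete group acting properly on $G/H$ acts cocompactly if and only if its virtual cohomological dimension is $\dim(\mathfrak p\cap\mathfrak q)$ [K89, Corollary 5.5]. This holds for $\rho(\Gamma)$, hence for the isomorphic group $\rho_{\rm red}(\Gamma)$. ∎
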